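\documentclass[letterpaper,10pt]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsfonts,amsmath}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ep}{\mbox{$\quad\blacksquare$}}
\newcommand{\proof}[1]{\par\smallskip\noindent\textbf{Proof #1: }}
\newcommand{\minus}{\smallsetminus}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\bd}{\partial_\infty}
\newcommand{\Stab}{\mathrm{Stab}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Boundary decompositions and co-compactness for cubulations of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a group $G$ act geometrically on a CAT(0) space $X$, preserving a uniform halfspace system $\HH$. Guralnik defined a map $\rho$ from $\bd X$ to the Roller boundary $\Re\HH$ and proved that $G$ acts co-compactly on the dual cubing if $\rho$ attains every non-principal class. He left the converse open.

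We prove that the action is co-compact if and only if $\rho$ attains every class of codimension one. We then show that $\rho$ attains all non-principal classes if and only if the action is co-compact and the stabilizers of nested halfspaces satisfy a chain condition.

Finally, we disprove the converse. We exhibit a non-positively curved complex made of twenty squares whose fundamental group violates Guralnik's hypothesis for every choice of $X$ and $\HH$. The universal cover of this complex contains convex staircases, and its fundamental group is not a hierarchically hyperbolic group.
\end{abstract}

\section{Introduction}
A group $G$ which acts geometrically on a CAT(0) space $X$ and preserves a discrete system $\HH$ of convex halfspaces also acts on a cubing $C(\HH)$, by the construction of Sageev \cite{Sa}. Co-compactness may be lost on the way. For the Euclidean triangle group of type $(3,3,3)$ with its reflection walls, $X$ is a plane while $C(\HH)$ is three-dimensional Euclidean space.

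Guralnik \cite{Gu1} proposed to detect this phenomenon at infinity. He ordered the set $\Re\HH$ of almost-equality classes of ultrafilters on $\HH$, whose least element is the vertex set $\Pi$ of $C(\HH)$, and constructed a boundary decomposition map $\rho:\bd X\to\Re\HH$. His main result \cite[theorem 6.1]{Gu1}, which extends work of Williams on Coxeter groups \cite{Wil}, concerns \emph{uniform} systems. It says that if $\rho(\bd X)=\Re\HH\minus\{\Pi\}$, then $G$ acts co-compactly on $C(\HH)$. He left open whether the converse holds, even when $X$ is itself a cubing \cite[question 5.1 and section 6]{Gu1}.\\

Later work has tied this problem to \emph{staircases}, the subcomplexes of the square-tiled quadrant lying under an unbounded monotone function. A sublinear staircase has a class that no geodesic ray represents; see \cite[section 5.4.1]{Gu1} and the systematic study by Fern\'os, Futer and Hagen \cite{FFH}. Behrstock and Hagen conjectured that a co-compact locally finite cubing is \emph{fully visible}, which would exclude convex staircases \cite[conjecture 2.8]{BeHa}. The strongest positive result we know of is due to Hagen and Susse \cite{HS}. They proved full visibility under a Noetherian condition on intersections of hyperplane stabilizers (NICC), which holds whenever there is a factor system. In the other direction, Shepherd \cite{Sh} constructed co-compact cubings without factor systems. He recorded as open both the existence of convex staircases in co-compact cubings and the question of Behrstock, Hagen and Sisto \cite[question A]{BHS} whether all co-compactly cubulated groups are hierarchically hyperbolic.\\

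In this work we determine exactly what $\rho$ says about co-compactness. Under the standing hypotheses of Guralnik's theorem we prove the following.
\begin{description}
\item[A criterion for co-compactness.] $G$ acts co-compactly on $C(\HH)$ if and only if every minimal non-principal class lies in the image of $\rho$ (theorem \ref{thm:cocompact}).
\item[A criterion for surjectivity.] $\rho(\bd X)=\Re\HH\minus\{\Pi\}$ if and only if the action on $C(\HH)$ is co-compact and, for every chain $h_1>h_2>\cdots$ in $\HH$, the groups $\Stab(h_1)\cap\dots\cap\Stab(h_n)$ are eventually commensurable (theorem \ref{thm:onto}). In particular, the converse of Guralnik's theorem holds for the reflection walls of a Coxeter group.
\item[Failure of the converse.] There is a group $\Gamma$, acting freely and co-compactly on a CAT(0) square complex, such that $\rho$ misses a non-principal class for \emph{every} geometric action of $\Gamma$ on a CAT(0) space and \emph{every} invariant uniform system (theorem \ref{thm:example}).
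\end{description}
The same example answers the related questions above. The square complex contains convex staircases, so the conjecture of Behrstock and Hagen is false (proposition \ref{prop:staircase}). The group $\Gamma$ has no universal acylindrical action, and hence is not a hierarchically hyperbolic group (theorem \ref{thm:acyl}). The earlier example of a group with no universal acylindrical action, due to Abbott \cite{Ab}, is not finitely presented.\\

Several ideas are borrowed. The first criterion is proved by sharpening the escaping-path argument of Williams and Guralnik. The chain condition is the restriction of NICC to nested halfspaces, and lemma \ref{lemma:join} is a version of the visibility theorem of Hagen and Susse. The necessity of the condition, and the passage to an arbitrary space $X$, are new as far as we know.

The group $\Gamma$ combines three known constructions. We start with a lattice in a product of trees given by a linear bireversible automaton, of the kind studied in \cite{BDR,SkSt}. We double it along a free subgroup, as Wise does in \cite{Wi}, and we form an HNN extension modelled on Shepherd's \cite{Sh}.

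\section{Preliminaries: halfspace systems and their boundaries.}
Throughout, $G$ acts properly and co-compactly by isometries on a proper CAT(0) space $X$. The notions in this section come from \cite{Ro,Gu1,Gu2}. We include short proofs of the facts we need, in the form in which we need them.

\subsection{Halfspaces and ultrafilters.}
A \emph{halfspace} is a non-empty open convex set $h$ such that $h^\ast=X\minus\cl h$ is non-empty and convex and $h^{\ast\ast}=h$. We do not count $\varnothing$ and $X$ as halfspaces. The \emph{wall} $W(h)=\cl h\cap\cl{h^\ast}$ is closed and convex, and $X=h\sqcup W(h)\sqcup h^\ast$. Two halfspaces $h,k$ are \emph{transverse} if each of $h,h^\ast$ meets each of $k,k^\ast$.

We fix a $G$-invariant \emph{halfspace system} $\HH$. This is a family of halfspaces, closed under $\ast$ and ordered by inclusion, such that
\begin{itemize}
\item[$\mathbf{(H1)}$] every compact set meets only finitely many walls;
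\item[$\mathbf{(H2)}$] there is no infinite family of pairwise transverse members.
\end{itemize}
By a \emph{descending chain} we always mean an infinite strictly descending sequence. By $\mathbf{(H1)}$, order intervals in $\HH$ are finite, and every descending chain $(h_n)$ satisfies
\begin{equation}\label{eq:far}
d(x,h_n)\to\infty\qquad\text{for all }x\in X.
\end{equation}
Indeed, a ball which meets both $h_1^\ast$ and $h_n$ meets $W(h_n)$.

An \emph{ultrafilter} is a subset $\sigma\subset\HH$ which contains exactly one member of each pair $\{h,h^\ast\}$ and has no two disjoint members. It is upward closed. To \emph{reverse} $h\in\sigma$ is to replace it by $h^\ast$. Reversing all $k\in\sigma$ with $k\leq h$ produces another ultrafilter \cite[section 3.2]{Gu1}. We put $\Delta(\sigma,\sigma')=|\sigma\minus\sigma'|$ and call $\sigma,\sigma'$ \emph{almost equal} if this is finite.

A point $x$ \emph{supports} $\sigma$ if $\sigma$ contains every halfspace containing $x$. Every point supports an ultrafilter, and a bounded set supports only finitely many. Thus the set $\Pi_0$ of ultrafilters supported by some point is $G$-finite, and it lies in a single almost-equality class $\Pi$, the \emph{principal class}. The cubing $C(\HH)$ has vertex set $\Pi$ and edge-path metric $\Delta$. The neighbours of a vertex arise by reversing one of its minimal elements. Any $n$ pairwise transverse halfspaces give an $n$-cube.

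Let $\pi_0\in\Pi_0$ be supported by $o$. No member of $\pi_0^\ast=\{h^\ast\,|\,h\in\pi_0\}$ contains $o$, so each member of $\pi_0^\ast$ lies below only finitely many others. An ultrafilter $\sigma$ is determined by
\[N(\sigma)=\sigma\minus\pi_0 .\]
The sets arising in this way are precisely the upward closed subsets of $\pi_0^\ast$ whose members intersect pairwise, and $\sigma\in\Pi$ exactly when $N(\sigma)$ is finite.

\subsection{Almost-equality classes and descending chains.}
The \emph{Roller boundary} $\Re\HH$ is the set of almost-equality classes. It is ordered by declaring $\Sigma\leq\Sigma'$ when $\Sigma'$ lies in the Tychonoff closure of $\Sigma$. For $\sigma\in\Sigma$, let $D(\Sigma)$ be the set of halfspaces which begin a descending chain contained in $\sigma$. This set is upward closed and does not depend on $\sigma$. By \eqref{eq:far}, $D(\Pi)=\varnothing$.

\begin{lemma}\label{lemma:classes}
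\begin{enumerate}
\item A class $\Sigma$ is determined by $D(\Sigma)$, and $\Sigma\leq\Sigma'$ if and only if $D(\Sigma)\subseteq D(\Sigma')$.
\item For each descending chain $(h_n)$ there is a class $\Sigma$ such that $D(\Sigma)=\{k\,|\,k\geq h_n\text{ for some }n\}$. We say that the chain \emph{generates} $\Sigma$.
\item $\Re\HH$ contains no infinite strictly decreasing sequence.
\end{enumerate}
\end{lemma}
\proof{} If two halfspaces intersect and so do their complements, then they are comparable or transverse. By Ramsey's theorem and $\mathbf{(H2)}$, an infinite family in which every pair is of this kind contains an infinite monotone sequence.

(1) If $\sigma\minus\sigma'$ is infinite, this remark gives a descending chain in $\sigma\minus\sigma'$ or in $\sigma'\minus\sigma$. Hence distinct classes have distinct sets $D$.

If $h\in\sigma\minus D(\Sigma)$ with $\sigma\in\Sigma$, the same remark shows that only finitely many members of $\sigma$ lie below $h$. Reversing them gives a member of $\Sigma$ containing $h^\ast$. So $D(\Sigma)$ is the intersection of all members of $\Sigma$. By Helly's theorem \cite[section 2.2]{Gu1}, the closure of $\Sigma$ then consists of the ultrafilters containing $D(\Sigma)$. Finally, $\sigma'\in\Sigma'$ contains $D(\Sigma)$ if and only if $D(\Sigma')$ does.

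(2) Take the class of the ultrafilter $\sigma$ with $N(\sigma)=\{k\in\pi_0^\ast\,|\,k\geq h_n\text{ for some }n\}$. By \eqref{eq:far}, almost all terms of any descending chain lie in $\pi_0^\ast$, and the formula for $D(\Sigma)$ follows.

(3) Suppose $\Sigma_1>\Sigma_2>\cdots$. Each difference $D(\Sigma_i)\minus D(\Sigma_{i+1})$ contains a descending chain. Choose successively a term $t_i$ of the $i$-th chain with $o\in t_i^\ast$ and containing none of $t_1,\dots,t_{i-1}$. For $j<i$ we cannot have $t_i\leq t_j$, as $t_j\notin D(\Sigma_i)$. The $t_i$ all lie in $D(\Sigma_1)$, so they intersect pairwise. Hence they are pairwise transverse, contrary to $\mathbf{(H2)}$.\ep\\

We call a class \emph{minimal} if it is a minimal element of $\Re\HH\minus\{\Pi\}$. By (3), every non-principal class dominates a minimal one. A non-principal class $\Sigma$ is minimal exactly when every descending chain in $D(\Sigma)$ generates $\Sigma$. These are the classes of \emph{codimension one} in the terminology of \cite{Gu1}.

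\subsection{Uniform systems and the map $\rho$.}
For $\xi\in\bd X$ put $T(\xi)=\{h\in\HH\,|\,\xi\notin\bd\cl{h^\ast}\}$. This set is upward closed, and its members intersect pairwise. Let $r$ be a ray with endpoint $\xi$. Since $d(r(t),h^\ast)$ is a convex function of $t$, and $\cl{h^\ast}\cup\bd\cl{h^\ast}$ is closed in $X\cup\bd X$, we have:
\begin{itemize}
\item[$\mathbf{(T1)}$] if $h\in T(\xi)$, then $d(r(t),h^\ast)$ grows linearly; otherwise it is bounded;
\item[$\mathbf{(T2)}$] if $r(0)\notin h$ and $r(t)\in h$ for some $t$, then $h\in T(\xi)$;
\item[$\mathbf{(T3)}$] if $h\in T(\xi)$, then $h$ contains all points of $X$ close to $\xi$ in the cone topology, and $h\in T(\eta)$ for all $\eta\in\bd X$ close to $\xi$.
\end{itemize}
\begin{defn} $\HH$ is \emph{uniform} if, for each $\xi\in\bd X$, the set $T(\xi)$ is non-empty and has no minimal element.
\end{defn}
This is equivalent to the definition in \cite{Gu1}. The extra requirement made there, that the complement of the smaller halfspace meet a given neighbourhood of $\xi$, follows from \eqref{eq:far}. The standard halfspace system of a locally finite, finite-dimensional cubing is uniform, because a point far from a halfspace is separated from it by a hyperplane. \emph{From now on $\HH$ is uniform.}

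By definition, $\rho(\xi)$ is the least class having a member which contains $T(\xi)$. By uniformness, any such class satisfies $D(\Sigma)\supseteq T(\xi)$. Equality holds for the class of the ultrafilter with $N(\sigma)=T(\xi)\cap\pi_0^\ast$. Therefore
\begin{equation}\label{eq:rho}
D(\rho(\xi))=T(\xi),\qquad\text{and}\qquad\rho(\xi)\leq\Sigma\iff T(\xi)\subseteq\sigma\text{ for }\sigma\in\Sigma .
\end{equation}
In particular, $\rho(\xi)\neq\Pi$.

\begin{lemma}[compare \cite{Gu2}]\label{lemma:uniform} For every $m$ there is $R_m$ such that:
\begin{enumerate}
\item if $d(x,x')\geq R_m$, then at least $m$ halfspaces $h$ satisfy $x'\in h$ and $x\in h^\ast$;
\item if $d(x,h^\ast)\geq R_m$, then $x$ lies in at least $m$ halfspaces $k<h$.
\end{enumerate}
Moreover, $C(\HH)$ is locally finite.
\end{lemma}
\proof{} Suppose (1) fails for pairs $x_n,x_n'$ with $d(x_n,x'_n)\to\infty$. Translating by $G$ and passing to a subsequence, we may assume that $(x_n)$ is bounded and $x_n'\to\xi\in\bd X$. Any $m$ sufficiently late terms of a descending chain in $T(\xi)$ give a contradiction, by \eqref{eq:far} and $\mathbf{(T3)}$.

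Suppose (2) fails for $x_n,h_n$ with $d(x_n,h_n^\ast)\to\infty$, and let $p_n\in W(h_n)$ be the projection of $x_n$ to $\cl{h_n^\ast}$. We may assume that $(p_n)$ converges, that $h_n=h$ is constant, and that the segments $[p_n,x_n]$ converge to a ray $r$. Then $d(r(t),h^\ast)=t$, so $h\in T(r(\infty))$. Any $m$ members of $T(r(\infty))$ below $h$ contain $x_n$ for large $n$, a contradiction.

Finally, let $\sigma\in\Pi$ and $m=\Delta(\sigma,\pi_0)$. If $h\in\sigma$ and $d(o,h^\ast)\geq R_{m+1}$, then $\pi_0$ has $m+1$ members strictly below $h$, and one of them lies in $\sigma$. Hence every minimal element of $\sigma$ either lies in $N(\sigma)$ or has its wall within $R_{m+1}$ of $o$.\ep

\begin{lemma}[compare {\cite[section 5.1]{Gu1}}]\label{lemma:opposite} If $\angle(\xi,\eta)=\pi$, then some $h\in T(\xi)$ has $h^\ast\in T(\eta)$.
\end{lemma}
\proof{} Choose $x_n$ with $\angle_{x_n}(\xi,\eta)\to\pi$. After passing to a subsequence, there are $g_n\in G$ with $g_nx_n\to x$, $g_n\xi\to\xi'$ and $g_n\eta\to\eta'$. Angles are upper semicontinuous \cite[II.9.2]{BH}, so $x$ lies on a line from $\eta'$ to $\xi'$. Choose $k\in T(\xi')$ with $x\in k^\ast$. Applying $\mathbf{(T2)}$ to this line gives $k^\ast\in T(\eta')$. By $\mathbf{(T3)}$, $h=g_n^{-1}k$ works for large $n$.\ep

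\section{Co-compact actions.}
\begin{thm}\label{thm:cocompact} Let $G$ act geometrically on a CAT(0) space $X$, preserving a uniform halfspace system $\HH$. The following are equivalent:
\begin{enumerate}
\item $G$ acts co-compactly on $C(\HH)$;
\item every non-principal class dominates an element of $\rho(\bd X)$;
\item every minimal class lies in $\rho(\bd X)$.
\end{enumerate}
\end{thm}
When $X$ is a cubing with its standard halfspaces, (3) is proved in \cite[section 5.4.1]{Gu1}.

\proof{} Conditions (2) and (3) are equivalent because $\rho$ omits $\Pi$ and every non-principal class dominates a minimal one. Since $C(\HH)$ is locally finite and $\Pi_0$ is $G$-finite, (1) holds if and only if $\Delta(-,\Pi_0)$ is bounded on $\Pi$.

Assume that $\Delta(-,\Pi_0)\leq\kappa$, and let $\sigma$ be an ultrafilter outside $\Pi$. Exhausting $N(\sigma)$ by finite upward closed sets, we get vertices $\pi_n\to\sigma$ with $\Delta(\pi_0,\pi_n)\to\infty$. Choose $\tau_n\in\Pi_0$ within $\kappa$ of $\pi_n$, supported by a point $x_n$. The $x_n$ leave every bounded set, so we may assume $x_n\to\xi\in\bd X$. Given $h\in T(\xi)$, pick $\kappa+1$ members of $T(\xi)$ below $h$. For large $n$ they all contain $x_n$, and so belong to $\tau_n$. One of them then belongs to $\pi_n$, whence $h\in\pi_n$. Thus $T(\xi)\subseteq\sigma$, and (2) follows from \eqref{eq:rho}.

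Now assume that $\Delta(-,\Pi_0)$ is unbounded. As $\Pi_0$ is $G$-finite, we can choose the base $\pi_0\in\Pi_0$ and vertices $\pi_n$ so that
\begin{equation}\label{eq:escape}
\Delta(\pi_n,\pi_0)=\Delta(\pi_n,\Pi_0)\to\infty .
\end{equation}
Pass to a subsequence converging to an ultrafilter $\sigma$. For each $m$, local finiteness gives a vertex at distance $m$ from $\pi_0$ which lies on a geodesic from $\pi_0$ to $\pi_n$ for infinitely many $n$. Hence $|N(\sigma)|\geq m$ for all $m$, and $\sigma\notin\Pi$.

Suppose $T(\xi)\subseteq\sigma$ for some $\xi$. Let $r$ be the ray to $\xi$ from a point $o$ supporting $\pi_0$. The ultrafilter $\tau$ with $N(\tau)=\{h\in\pi_0^\ast\,|\,r(t)\in h\}$ is supported by $r(t)$. The finite set $N(\tau)$ is non-empty for large $t$, and it lies in $T(\xi)$ by $\mathbf{(T2)}$. So $N(\tau)\subseteq N(\pi_n)$ for large $n$, and
\[\Delta(\pi_n,\tau)=\Delta(\pi_n,\pi_0)-|N(\tau)|<\Delta(\pi_n,\pi_0).\]
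This contradicts \eqref{eq:escape}. Hence (2) fails for the class of $\sigma$.\ep

\begin{remark} If (2) is read as saying that every ultrafilter outside $\Pi$ contains some $T(\xi)$, then the equivalence of (1) and (2) does not use $\mathbf{(H2)}$.
\end{remark}

\section{Surjectivity of $\rho$.}
Theorem \ref{thm:cocompact} involves only the minimal classes. Whether $\rho$ attains the others turns out to be an algebraic matter.

\begin{defn} We call $\HH$ \emph{Noetherian} if, for every descending chain $(h_n)$, the subgroups
\[G_n=\Stab_G(h_1)\cap\dots\cap\Stab_G(h_n)\]
satisfy $[G_n:G_{n+1}]<\infty$ for all large $n$.
\end{defn}

\begin{thm}\label{thm:onto} Let $G$ act geometrically on a CAT(0) space $X$, preserving a uniform halfspace system $\HH$. Then $\rho(\bd X)=\Re\HH\minus\{\Pi\}$ if and only if $G$ acts co-compactly on $C(\HH)$ and $\HH$ is Noetherian.
\end{thm}
In particular, surjectivity depends only on the action of $G$ on $C(\HH)$, and not on the geometry of $X$.

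By theorem \ref{thm:cocompact}, both sides of the equivalence imply co-compactness. So in sections \ref{sub:missing} and \ref{sub:attaining} we assume that $\Delta(-,\Pi_0)\leq\kappa$ on $\Pi$. The size of a transverse family is then bounded by $\dim C(\HH)<\infty$.

\subsection{Constructing a class outside the image.}\label{sub:missing}
A ray which enters a halfspace crosses the walls inside it at a linear rate, as the next lemma shows. We shall build a class whose walls are too sparse for this.

\begin{lemma}\label{lemma:linear} Let $\nu(x,h)$ be the number of halfspaces $k\leq h$ containing $x$. There is a constant $\lambda$ such that $d(x,h^\ast)\leq\lambda(1+\nu(x,h))$ for all $x$ and $h$.
\end{lemma}
\proof{} We may assume $x\in h$. Let $\tau$ be supported by $x$. A member of $\tau$ either contains $x$ or has its wall through $x$, and the number of walls through a point is uniformly bounded. So reversing all $k\in\tau$ with $k\leq h$ gives a vertex $\pi$ with $h^\ast\in\pi$ and $n=\Delta(\tau,\pi)\leq\nu(x,h)+\mathrm{const}$.

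Approximate the vertices of a geodesic from $\tau$ to $\pi$, within $\kappa$, by $\tau=\tau_0,\dots,\tau_n\in\Pi_0$, supported by points $x=x_0,\dots,x_n$. Lemma \ref{lemma:uniform}(1) gives $d(x_i,x_{i+1})<R_{2\kappa+2}$. Also $d(x_n,h^\ast)<R_{\kappa+1}$. Otherwise $\tau_n$ would have $\kappa+1$ members below $h$, one of which would lie in $\pi$, forcing $h\in\pi$. Adding these estimates proves the lemma.\ep

\begin{prop}\label{prop:missing} If $\HH$ is not Noetherian, then some non-principal class is not in $\rho(\bd X)$.
\end{prop}
\proof{} Let $(h_n)$ be a descending chain violating the definition. Let $\Phi_n$ be the set of halfspaces with finite $G_n$-orbit. These sets increase with $n$, and $h_1,\dots,h_n\in\Phi_n$. Since order intervals are finite, a halfspace lying between two members of $\Phi_n$ belongs to $\Phi_n$. By assumption, for each $n$ some $h_i$ is not in $\Phi_n$. For such an $i$, no halfspace $k\leq h_i$ is in $\Phi_n$. Put
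\[S_m=\{k\in\HH\,|\,h_i\leq k\leq h_m\text{ for some }i\}.\]

\emph{Step 1: for some $m$, all the sets $S_m\cap\Phi_n$ are finite.} Otherwise we can find $m_1<m_2<\cdots$ and infinite sets $A_j=S_{m_j}\cap\Phi_{n_j}$ such that no member of $A_j$ is contained in $h_{m_{j+1}}$. Given $p$, choose $t_p\in A_p,\dots,t_1\in A_1$, in this order, so that none contains one chosen before it. This is possible because each halfspace lies below only finitely many members of $S_1$. For $j<j'$ we also have $t_j\not\leq t_{j'}$, since $t_{j'}\leq h_{m_{j+1}}$. All the $t_j$ contain a common $h_i$ and miss $h_1^\ast$, so they are pairwise transverse. This is impossible for $p>\dim C(\HH)$.

\emph{Step 2: spreading out the chain.} Fix such an $m$. Put $h=h_m$, $S=S_m$, and $E_n=S\cap\Phi_n$ for $n\geq m$. The finite sets $E_n$ increase, contain $h$, and exhaust $S$. Fix $o\in h^\ast$, and let $\ell_n=n|E_n|$.

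We define elements $w_n\in G$ fixing $h$, starting with $w_m=1$. The pointwise stabilizer $G_n'$ of $E_n$ in $G_n$ has finite index, so every $k\in E_{n+1}\minus E_n$ has infinite $G'_n$-orbit. Only finitely many halfspaces contained in $h$ come within $\ell_n$ of the point $w_n^{-1}o\in h^\ast$. The elements $u\in G'_n$ which carry some $k\in E_{n+1}\minus E_n$ to one of these therefore form finitely many cosets of subgroups of infinite index. By Neumann's lemma \cite{Ne}, such cosets cannot cover $G_n'$. Hence there is $u\in G_n'$ for which $w_{n+1}=w_nu$ satisfies
\begin{equation}\label{eq:sparse}
d(o,w_{n+1}k)>\ell_n\qquad\text{for all }k\in E_{n+1}\minus E_n.
\end{equation}
Since $w_{n+1}$ agrees with $w_n$ on $E_n$, setting $\varphi(k)=w_nk$ for $k\in E_n$ defines an order-preserving injection $\varphi:S\to\HH$ with $\varphi(h)=h$. Let $\Sigma$ be the class generated by the chain $(\varphi(h_i))_{i\geq m}$.

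\emph{Step 3: $\Sigma$ is not attained.} Let $k\in D(\Sigma)$ with $k\leq h$. Then $\varphi(h_i)\leq k$ for some $i\geq m$. For $n\geq i$ we get $h_i\leq w_n^{-1}k\leq h$, so $w_n^{-1}k\in E_n$ and $k\in\varphi(S)$. By \eqref{eq:sparse}, at most $|E_n|$ such halfspaces $k$ come within $\ell_n$ of $o$.

Suppose $\Sigma=\rho(\xi)$, and let $r$ be the ray from $o$ to $\xi$. Then $h\in T(\xi)$. By $\mathbf{(T1)}$ and lemma \ref{lemma:linear}, there is $c>0$ with $\nu(r(t),h)\geq ct$ for all large $t$. Every halfspace counted by $\nu(r(t),h)$ comes within $t$ of $o$, and lies in $T(\xi)=D(\Sigma)$ by $\mathbf{(T2)}$. Taking $t=\ell_n$ gives $cn|E_n|\leq|E_n|$ for all large $n$, which is absurd.\ep

\subsection{Attaining every class.}\label{sub:attaining}
\begin{lemma}\label{lemma:join} Suppose $\HH$ is Noetherian. For every class $\Sigma$ and every $h\in D(\Sigma)$, there is a minimal class $\Sigma'\leq\Sigma$ with $h\in D(\Sigma')$.
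\end{lemma}
\proof{} By lemma \ref{lemma:classes}(3), the set of classes $\Sigma'\leq\Sigma$ with $h\in D(\Sigma')$ has a minimal element; call it $\Sigma'$. Any descending chain $h=h_1>h_2>\cdots$ in $D(\Sigma')$ generates $\Sigma'$. Fix such a chain, and choose $l$ so that every $h_n$ has finite $G_l$-orbit.

Suppose $\Sigma'$ is not a minimal class. By theorem \ref{thm:cocompact} there is $\xi$ with $\rho(\xi)<\Sigma'$. Then $h\notin T(\xi)$, so no $h_n$ lies in $T(\xi)$. No $h_n^\ast$ does either, because $T(\xi)\subseteq D(\Sigma')$. A ray $r$ with endpoint $\xi$ therefore stays at bounded distance from each of $W(h_1),\dots,W(h_l)$.

Choose a descending chain $(k_j)$ in $T(\xi)$ with $r(0)\in k_1^\ast$. Choose points $r(t_j)\in W(k_j)$, and elements $g_j\in G$ carrying them into a fixed compact set. By $\mathbf{(H1)}$, the tuple $(g_jh_1,\dots,g_jh_l,g_jk_j)$ takes only finitely many values, and after passing to a subsequence it is constant. Then $u_j=g_j^{-1}g_1$ lies in $G_l$, and $u_jk_1=k_j$.

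Since $k_1\in D(\Sigma')$, it contains some $h_n$. So every $k_j$ contains a member of the finite set $G_l\cdot h_n$. Hence $d(r(0),k_j)$ is bounded, contradicting \eqref{eq:far}.\ep

\subsubsection{Finishing the proof.}
\proof{of theorem \ref{thm:onto}} In view of proposition \ref{prop:missing}, it remains to attain a given class $\Sigma\neq\Pi$ when $\HH$ is Noetherian.

Let $\Sigma_1,\dots,\Sigma_p\leq\Sigma$ be distinct minimal classes. A descending chain in $D(\Sigma_j)$ generates $\Sigma_j$, so it eventually leaves $D(\Sigma_i)$ for each $i\neq j$. We may therefore choose
\[k_j\in D(\Sigma_j)\minus\bigcup_{i\neq j}D(\Sigma_i)\qquad\text{with }o\in k_j^\ast.\]
The $k_j$ are pairwise incomparable and lie in $D(\Sigma)$, so they are pairwise transverse. Thus $p\leq\dim C(\HH)$, and we may assume that our list contains all the minimal classes dominated by $\Sigma$. By theorem \ref{thm:cocompact}, $\Sigma_j=\rho(\xi_j)$ for some $\xi_j$. Consider the sets
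\[Q=\{\xi\,|\,T(\xi)\subseteq D(\Sigma)\}=\bigcap_{h\notin D(\Sigma)}\bd\cl{h^\ast},\qquad Q_j=Q\cap\bd\cl{k_j^\ast}.\]
We have $\xi_i\in Q$ for all $i$, and $\xi_i\in Q_j$ for $i\neq j$. Moreover $\bigcap_jQ_j=\varnothing$: for $\xi\in Q$, the class $\rho(\xi)$ dominates some $\Sigma_j$, and then $k_j\in T(\xi)$.

Give $\bd X$ the angular metric. It is a complete CAT(1) space, and the boundary of a closed convex subset of $X$ is an isometrically embedded complete CAT(1) subspace \cite[II.9.8, II.9.13]{BH}. By lemma \ref{lemma:opposite}, any two points of $Q$ are at distance less than $\pi$. So $Q$ and the $Q_j$ are closed and convex, and geodesics in $Q$ are unique and depend continuously on their endpoints \cite[II.1.4]{BH}. Iterated geodesic coning now gives a continuous map $f$ from a $(p-1)$-simplex to $Q$. It sends the $j$-th vertex to $\xi_j$, and the face opposite that vertex into $Q_j$.

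The closed sets $f^{-1}(Q_j)$ have empty intersection, so by Sperner's lemma they do not cover the simplex. (If they did, the normalized distances to them would define a self-map of the simplex preserving every face and missing the interior.) Hence there is $\xi\in Q$ with $k_j\in T(\xi)$ for all $j$.

Apply lemma \ref{lemma:join} to $\rho(\xi)$ and $k_j$. The resulting minimal class is dominated by $\Sigma$ and contains $k_j$ in its set $D$, so it is $\Sigma_j$. Thus $D(\Sigma_j)\subseteq T(\xi)$ for all $j$. Applied to $\Sigma$, the same lemma gives $D(\Sigma)=\bigcup_jD(\Sigma_j)$. So $T(\xi)=D(\Sigma)$, and $\rho(\xi)=\Sigma$.\ep

\subsection{Example: Coxeter groups and factor systems.}
\begin{cor}\label{cor:positive} The map $\rho$ attains every non-principal class in each of the following cases:
\begin{enumerate}
\item $G$ is an infinite Coxeter group of finite rank, $\HH$ is the system of reflection halfspaces in its Davis--Moussong complex, and $G$ acts co-compactly on $C(\HH)$;
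\item $G$ acts co-compactly on $C(\HH)$, and this cubing has a factor system in the sense of \cite{HS}.
\end{enumerate}
\end{cor}
\proof{} (1) The system is uniform \cite[section 4.2]{Gu1}. The stabilizer of a wall is the centralizer of the corresponding reflection. Since $G$ is linear, it satisfies the descending chain condition on centralizers. So $\HH$ is Noetherian.

(2) The action on $C(\HH)$ is proper, by lemma \ref{lemma:uniform}(1). By \cite[theorem A]{HS} it satisfies NICC: the successive intersections of a sequence of conjugates of a hyperplane stabilizer are eventually finite or eventually commensurable. Any descending chain has a subchain in a single $G$-orbit. Since order intervals are finite, the Noetherian condition for the subchain implies it for the whole chain.\ep

\section{A cubulated group for which $\rho$ is never onto.}
Let $K$ be the presentation complex of the group $\Gamma$ with \emph{horizontal} generators $x_i,x'_i$, \emph{vertical} generators $y_j$ and $z$, where $i,j\in\FF_3$, and the twenty relations
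\begin{equation}\label{eq:pres}
x_i\,y_{j+i}=y_j\,x_{j-i},\qquad x'_i\,y_{j+i}=y_j\,x'_{j-i},\qquad x_0z=zx_0,\qquad x'_0z=zx'_0 .
\end{equation}
We draw each of the first eighteen squares with indices $i$ on the bottom, $j$ on the left, $j+i$ on the right and $j-i$ on top. Any two of these four linear forms on $\FF_3^2$ are independent, so a square of $K$ is determined by any one of its corners. The link of the vertex is therefore a bipartite graph without multiple edges, and the universal cover $\widetilde K$ is a CAT(0) square complex.

\begin{thm}\label{thm:example} Let $\Gamma$ act geometrically on any CAT(0) space $X$, preserving a uniform halfspace system $\HH$. Then $\HH$ is not Noetherian, and so $\rho(\bd X)\neq\Re\HH\minus\{\Pi\}$.
\end{thm}
For $X=\widetilde K$ with its standard halfspaces we have $C(\HH)=\widetilde K$, on which $\Gamma$ acts co-compactly. So the converse of \cite[theorem 6.1]{Gu1} is false. Since $\widetilde K$ has no free faces, it is geodesically complete, and \cite[question 5.1]{Gu1} has a negative answer as well.

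\subsection{Commuting subgroups.}
The horizontal generators span a locally convex subgraph of $K$, so they generate a free group. The same holds for the vertical generators. The free subgroups
\[F=\langle x_0,x_0'\rangle,\qquad L=\langle y_0,z\rangle\]
commute with each other. The \emph{level} of an element of $\Gamma$ is its image under the homomorphism to $\ZZ$ sending horizontal generators to $1$ and vertical ones to $0$. A word traces a path of levels, starting at $0$. Put
\[b_n=x_0^{\,n}\,x_0'\,x_0^{-n-1},\qquad B_k=\langle b_0,\dots,b_{k-1}\rangle,\qquad B=\bigcup_{k\geq1}B_k .\]
The $b_n$ with $n\geq0$ form a free basis of $B$. The subgroup $B_k$ consists of the reduced words in $F$ whose path of levels stays in $[0,k]$ and ends at $0$. For $k\geq1$ let
\[\beta_k=y_{j_0}y_{j_1}\cdots y_{j_k},\qquad j_n=\binom kn\bmod 3 .\]

\begin{lemma}\label{lemma:strip} Fix $k\geq1$. There is a periodic sequence $(\varepsilon_n)_{n\in\ZZ}$ in $\FF_3$, with $\varepsilon_0=\dots=\varepsilon_{k-1}=0$ and $\varepsilon_k=1$, which has the following property. For each reduced word $f\in F$ there is a rectangle of squares with bottom $f$ and left side $\beta_k$. Its top is the reduced word $\tilde f$ obtained from $f$ by giving the index $\varepsilon_n$ to every letter which passes between levels $n$ and $n+1$. If $f$ has level $0$, then its right side is $\beta_k$.

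In particular, $\beta_k$ commutes with $B_k$. If $e\in B\minus B_k$, then $\beta_k^{-1}e\beta_k=\tilde e$ has a letter of non-zero index.
\end{lemma}
\proof{} Let $\beta$ be a positive word of length $k+1$ in the $y_j$. There is a unique column of squares with bottom $x_0$ and left side $\beta$. Its right side is a word $\beta'$ of the same kind. The map $\beta\mapsto\beta'$ is a permutation, since a square is also determined by its bottom and right sides. Let $\beta^{(n)}$, $n\in\ZZ$, be the iterates of $\beta^{(0)}=\beta_k$. The columns give relations
\[x_0\,\beta^{(n+1)}=\beta^{(n)}x_{\varepsilon_n},\qquad x'_0\,\beta^{(n+1)}=\beta^{(n)}x'_{\varepsilon_n},\]
with $(\varepsilon_n)$ periodic. Placing these columns and their mirror images side by side gives the rectangle. Two consecutive letters of $\tilde f$ cancel only if the corresponding letters of $f$ do.

To compute $\varepsilon_n$ for $n\geq0$, record the indices along an infinite row of squares by series in $\FF_3[[t]]$. If the bottom has series $P$ and the left side is $y_j$, then the vertical edges have series $(j+tP)/(1-t)$. The top therefore has series
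\[\frac{j}{1-t}+\psi P,\qquad\text{where }\psi=\frac{t}{1-t}-1 .\]
Starting with $P=0$ and stacking the $k+1$ rows of $\beta_k$, we obtain
\[\sum_{n\geq0}\varepsilon_nt^n=\frac1{1-t}\sum_{n=0}^k\binom kn\psi^{k-n}=\frac{(1+\psi)^k}{1-t}=\frac{t^k}{(1-t)^{k+1}} .\]
This gives the stated values. For the last assertion, note that a word in $B\minus B_k$ passes between levels $k$ and $k+1$.\ep\\

We recall some facts on Morse elements. Being Morse is a quasi-isometry invariant, so it does not depend on the geometric action. If an element has an axis in a proper CAT(0) space which bounds no flat half-plane, then it is contracting \cite[theorem 5.4]{BF}, hence Morse \cite{ChSu}. An axis of a Morse element cannot bound arbitrarily wide flat strips.

\begin{lemma}\label{lemma:morse} Let $v\in L$ be a reduced word beginning and ending with the letter $z$. Let $a=\beta_kv\beta_k^{-1}$, $e\in B\minus B_k$ and $q\geq1$. Then $a\,e^{-1}a^qe$ is Morse.
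\end{lemma}
\proof{} Our element is conjugate to $v\,\tilde e^{-1}v^q\tilde e$. By lemma \ref{lemma:strip}, $\tilde e=f_1uf_2$, where $f_1,f_2\in F$ and $u$ is a reduced horizontal word beginning and ending with letters of non-zero index. Since $v$ commutes with $F$, the element is conjugate to $v\,u^{-1}v^qu$.

Consider the bi-infinite edge path in $\widetilde K$ which reads this word periodically. Inside each of the four subwords, consecutive edges define distinct vertices in the same part of the link, so they are at link distance at least $\pi$. At each junction, a $z$-edge meets a horizontal edge of non-zero index. These lie in different parts of the link and are not adjacent, so their distance is at least $3\pi/2$. The path is thus an axis, and it bounds no flat half-plane.\ep

\subsection{Proof of theorem \ref{thm:example}.}
We construct a descending chain inside a single $B$-orbit of halfspaces.

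\emph{Step 1: there are $h\in\HH$ and a power $b$ of $b_0$ with $bh<h$.} Let $\xi^\pm$ be the endpoints of an axis of $b_0$ in $X$. Let $\mathcal W$ be the set of $h\in T(\xi^+)$ with $h^\ast\in T(\xi^-)$. It is non-empty, by \eqref{eq:far} and $\mathbf{(T2)}$, and it is preserved by the centralizer of $b_0$. The walls of its members cross the axis, so $\mathcal W$ consists of finitely many $\langle b_0\rangle$-orbits.

Fix $h\in\mathcal W$. Its $\langle b_0\rangle$-translates are distinct, since $h$ contains one end of the axis and misses the other. They intersect pairwise, as do their complements. By $\mathbf{(H2)}$ two of them are comparable, which gives $b$. By \eqref{eq:far}, any given point lies in $b^nh$ for $n\ll0$, and in $b^nh^\ast$ for $n\gg0$.

\emph{Step 2: for each $k\geq1$, some element $a=\beta_kv\beta_k^{-1}$ as in lemma \ref{lemma:morse} fixes every member of $B_k\cdot h$.} The group $\beta_kL\beta_k^{-1}$ commutes with $B_k$, and in particular it permutes the $\langle b_0\rangle$-orbits in $\mathcal W$. For suitable $N>0$, the elements $\beta_ky_0^N\beta_k^{-1}$ and $\beta_kz^N\beta_k^{-1}$ preserve the orbit of $h$. Each acts on this orbit as a power of $b_0$. So for
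\[v=z^Ny_0^Nz^{-2N}y_0^{-N}z^N\]
the element $a$ fixes $h$. As it commutes with $B_k$, it fixes $B_k\cdot h$ pointwise.

\emph{Step 3: for each $k\geq1$, there is $c\in B\minus B_k$ with $ch<h$.} It suffices to arrange $ch\leq h$, as we may then replace $c$ by $bc$. Fix a point $o$. For $l\geq k$ choose $\gamma_l=b_lb^{n_l}$ so that $o\in\gamma_lh$ when $l$ is even, and $o\in\gamma_lh^\ast$ when $l$ is odd.

If $\gamma_ih\leq\gamma_jh$ for some $i\neq j$, take $c=\gamma_j^{-1}\gamma_i$. Otherwise, by $\mathbf{(H2)}$, there are distinct even $i,j$ with $\gamma_ih^\ast\leq\gamma_jh$, and distinct odd $i',j'$ with $\gamma_{i'}h\leq\gamma_{j'}h^\ast$. Then $c=\gamma_j^{-1}\gamma_i\gamma_{j'}^{-1}\gamma_{i'}$ satisfies $ch\leq\gamma_j^{-1}\gamma_ih^\ast\leq h$. In both cases $b_i$ has exponent sum $1$ in $c$, so $c\notin B_k$.

\emph{Step 4: extending a finite chain.} Let $\Psi$ be a finite chain $h=h_1>\dots>h_n=wh$ in $B\cdot h$, with $w\in B$. Let $M$ be the intersection of the stabilizers of its members. Choose $k$ with $w\in B_k$ and $\Psi\subset B_k\cdot h$. Take $a$ and $c$ from steps 2 and 3, and put $e=wc\in B\minus B_k$. Since $eh<h_n$, the chains $\Psi,e\Psi,e^2\Psi,\dots$ concatenate to a descending chain in $B\cdot h$.

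We claim that some term of this chain has infinite $M$-orbit. Suppose not. Since $a\in M$, some power $a^q$ with $q\geq1$ fixes $e\Psi$ pointwise. So $M$ contains $g=a\,e^{-1}a^qe$, which is Morse by lemma \ref{lemma:morse}. Each term of the chain is fixed by a power of $g$. Its wall is closed and convex, so it contains an axis of that power \cite[II.6.2]{BH}. All these lines are parallel to a fixed axis of $g$, and by \eqref{eq:far} they lie arbitrarily far from it. This axis therefore bounds arbitrarily wide flat strips, a contradiction.

Thus $\Psi$ extends to a finite chain of the same kind whose stabilizer has infinite index in $M$. Starting from $\Psi=(h)$ and repeating, we obtain a descending chain which shows that $\HH$ is not Noetherian. Theorem \ref{thm:onto} completes the proof.\ep

\subsection{Staircases.}
Following \cite{HS}, a \emph{staircase} is a square complex of the form $\bigcup_{n\geq0}[n,n+1]\times[t_n,\infty)$, where $0=t_0<t_1<\cdots$ are integers.

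\begin{prop}\label{prop:staircase} For any positive integers $m_0,m_1,\dots$, the complex $\widetilde K$ contains a convex staircase with $t_{k+1}-t_k\geq m_k$ for all $k$.
\end{prop}
\proof{} Put $\beta_0=1$. For each $k\geq0$ we build a rectangle $Y_k$ of width $k+1$. Take the rectangles of lemma \ref{lemma:strip} with bottom $x_0^{k+1}$ and left sides $\beta_k$ and $\beta_{k+1}$. Turn the first upside down and place it under the second. Delete the pairs of mirror-image rows coming from the common prefix of $\beta_k$ and $\beta_{k+1}$. The top now reads $x_0^{k+1}$, so we may add $m_k$ rows of $z$-squares.

The resulting rectangle $Y_k$ has top $x_0^{k+1}$ and, for $k\geq1$, bottom $x_0^kx_1$. Its left side is the non-empty reduced form of $\beta_k^{-1}\beta_{k+1}$, followed by $z^{m_k}$. Stacking $Y_0,Y_1,\dots$ with their left sides aligned gives a combinatorial map from a staircase to $K$.

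Every horizontal line of the staircase reads a positive word. The leftmost vertical line reads a reduced word. So does every other vertical line: as squares are determined by their corners, a cancellation on one side of a column forces one on the other side. At each concave corner a $z$-edge meets an $x_1$-edge, and these span no square of $K$. The map is therefore a local isometry, and it lifts to a convex embedding in $\widetilde K$.\ep\\

A convex staircase yields an invisible simplex in the simplicial boundary \cite{HS}, so \cite[conjecture 2.8]{BeHa} is false. The construction does not use the primed generators. The subcomplex of $K$ without them is of the kind considered by Shepherd \cite[section 3]{Sh}.

\subsection{Acylindrical actions.}
By theorem \ref{thm:example} and corollary \ref{cor:positive}, no proper co-compact cubulation of $\Gamma$ has a factor system. In fact $\Gamma$ is not a hierarchically hyperbolic group for any structure.

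An acylindrical action of a group on a hyperbolic space is \emph{universal} if every element which is loxodromic in some such action is loxodromic in this one. Every hierarchically hyperbolic group has a universal acylindrical action \cite[theorem A]{ABD}.

\begin{thm}\label{thm:acyl} The group $\Gamma$ has no universal acylindrical action. Consequently, it is not a hierarchically hyperbolic group.
\end{thm}
We use the elements $g_k=x_0z\beta_k$. They are analogues of the elements used by Shepherd to show that an action on a contact graph need not be acylindrical.

\begin{lemma}\label{lemma:contracting} Each $g_k$ is a contracting isometry of $\widetilde K$.
\end{lemma}
\proof{} Write $g=g_k$ and $\beta=\beta_k$. The hyperplanes dual to $z$-edges are disjoint, and they are dual to the Bass--Serre tree of $\Gamma$ as an HNN extension with stable letter $z$. Let $J$ be the one dual to the edges joining $F$ to $Fz$. Since $z$ occurs exactly once in $g$, the hyperplanes $g^nJ$ correspond to the consecutive edges of the axis of $g$ in this tree.

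A hyperplane crossing $J$ is dual to horizontal edges. All these edges begin at the same level, which we call the level of the hyperplane. We claim that the hyperplanes crossing both $J$ and $gJ$ have levels in a bounded set $I$.

The sides of $J$ and $gJ$ which face each other are the horizontal trees spanned by $x_0zF$ and $x_0z\beta F$. After translating by $(x_0z)^{-1}$, we may consider the trees $F$ and $\beta F$ instead. They lie in a convex copy of the universal cover of the $z$-free subcomplex of $K$. That subcomplex has a complete bipartite link, so its cover is a product of two trees. Suppose a hyperplane crosses $\beta F$ and is dual to the last edge of the reduced path $f\in F$ starting at $1$. The parallel path $\tilde f$ starting at $\beta$ is reduced and ends with an edge of the subtree $\beta F$, so it lies in $\beta F$. By lemma \ref{lemma:strip}, $f$ then passes between levels $n$ and $n+1$ only when $\varepsilon_n=0$. As $(\varepsilon_n)$ is periodic and non-zero, the claim follows.

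A hyperplane crossing $J$ and $g^nJ$ also crosses $gJ$ and $g^{n-1}J$. Since $g$ raises levels by $1$, its level lies in $I\cap(I+n-1)$, which is empty for large $n$. So $J$ and $g^nJ$ are strongly separated. A power of $g$ double-skewers this pair, and hence $g$ is contracting \cite[lemma 6.2]{CaSa}.\ep

\proof{of theorem \ref{thm:acyl}} By lemma \ref{lemma:contracting} and Sisto's theorem \cite{Si}, each $g_k$ lies in a virtually cyclic hyperbolically embedded subgroup. It is therefore loxodromic in some acylindrical action on a hyperbolic space \cite[theorem 1.4]{Os}. We show that, in any one acylindrical action on a hyperbolic space $Z$, only finitely many $g_k$ are loxodromic.

Loxodromic elements of such an action have virtually cyclic centralizers, and a subgroup containing no loxodromic element has bounded orbits \cite{Os}. Since $F$ commutes with $L$, it follows that an orbit $F\cdot p$ in $Z$ has finite diameter $\delta$. By acylindricity there is $R$ such that, whenever $d(p,p')\geq R$, only finitely many elements move both $p$ and $p'$ by at most $\delta$.

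For $0\leq n<k$, both $z$ and $\beta_k$ commute with $b_n$, so $g_kb_ng_k^{-1}=x_0b_nx_0^{-1}=b_{n+1}$. Hence
\[g_k^{\,k}\,b_0\,g_k^{-k}=b_k\in F .\]
All powers of $b_k$ therefore move both $p$ and $g_k^{\,k}p$ by at most $\delta$. So $d(p,g_k^{\,k}p)<R$, and the stable translation length of $g_k$ is less than $R/k$. But the stable translation lengths of the loxodromic elements of an acylindrical action are bounded away from zero \cite[lemma 2.2]{Bo}. Thus $g_k$ is not loxodromic when $k$ is large.\ep

\end{document}
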